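# Universal cycles on rationally connected threefolds and the decomposition of the diagonal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a rationally connected complex threefold with torsion-free cohomology has a universal codimension 2 cycle if and only if it has a cohomological decomposition of the diagonal. In particular, a smooth cubic threefold has such a cycle if and only if its CH₀ is universally trivial. With the theorem of Engel, de Gaay Fortman and Schreieder, this shows that the very general cubic threefold has no universal codimension 2 cycle, answering a question of Voisin. We also prove that an abelian variety has algebraic integral Künneth projectors if and only if it is a direct factor of a product of Jacobians. Finally, we answer a question of Colliot-Thélène on Brauer–Severi varieties over abelian varieties.

## 1. Introduction

All varieties are smooth and projective over $\mathbb C$. Curves may be disconnected, and $J(C)$ is the product of the Jacobians of the components of $C$.

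Let $X$ be a rationally connected threefold, with principally polarized intermediate Jacobian $(J,\theta)$ of dimension $g$. A cycle $Z\in CH^2(T\times X)$ induces an Abel–Jacobi homomorphism $\Phi_Z:\mathrm{Alb}(T)\to J$. It is a *universal codimension 2 cycle* if $T=J$ and $\Phi_Z=\mathrm{id}$. This is the analogue of the Poincaré divisor.

A *cohomological decomposition of the diagonal* is an equality
$$[\Delta_X]=[X\times x]+[\Gamma]\quad\text{in }H^6(X\times X,\mathbb Z),\tag{1}$$
where the cycle $\Gamma$ is supported on $D\times X$ for a proper closed subset $D\subset X$. Stably rational threefolds have one.

### Previous results

Voisin [V13, V17] proved that (1) exists if and only if the following three conditions hold:

- (i) $H^3(X,\mathbb Z)$ is torsion-free;
- (ii) $X$ has a universal codimension 2 cycle;
- (iii) the minimal class $\theta^{g-1}/(g-1)!$ is algebraic.

In [V15] she showed that (ii) fails for the desingularized very general 7-nodal quartic double solid, using the fact that (i) and (iii) hold there. In [V22a] she proved that there is always a surface $M$ and a cycle $Z$ with $\Phi_Z:\mathrm{Alb}(M)\cong J$.

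Whether the general cubic threefold satisfies (ii) was left open in [V15], [V22a, §3.2] and [V22b]. Engel, de Gaay Fortman and Schreieder [EGFS] proved that (iii) fails for the very general cubic. This does not decide (ii), since the implication known for cubics is (iii)⇒(ii) [V13].

Voisin [V22b] calls an abelian variety $A$ *split* if the Künneth projector onto $H_1(A,\mathbb Z)$ is algebraic. She showed that direct factors of products of Jacobians are split, and asked about the converse. She also showed that, for a Mumford–Tate general cubic, (ii) implies that $J$ is split.

### New results

Our main result is that (ii) implies (iii) for every rationally connected threefold.

**Theorem A.** *For a rationally connected threefold $X$, the following are equivalent.*

- (a) *$X$ has a universal codimension 2 cycle.*
- (b) *There are a curve $C$ and a cycle $Z\in CH^2(C\times X)$ such that $\Phi_Z:J(C)\to J$ is a split surjection of abelian varieties.*
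- (c) *A decomposition (1) holds modulo torsion.*

*These conditions imply that the minimal class of $J$ is algebraic.*

The new implication is (a)⇒(b). We prove it one prime at a time, by an argument that also applies in higher odd dimension (Theorem 4.1).

Say that $H^3_{nr}$ of $X$ is *universally trivial* if $H^3_{nr}(X_K,\mathbb Q/\mathbb Z)=H^3(K,\mathbb Q/\mathbb Z)$ for every field $K\supset\mathbb C$. A *universal 0-cycle* on a variety $Y$ is a cycle in $CH^{\dim Y}(\mathrm{Alb}(Y)\times Y)$ inducing the identity of $\mathrm{Alb}(Y)$.

**Corollary B.**

1. *A rationally connected threefold has a cohomological decomposition of the diagonal if and only if its Brauer group vanishes and its $H^3_{nr}$ is universally trivial.*
2. *For a smooth cubic threefold $X$, the following are equivalent:*
   - *$X$ has a universal codimension 2 cycle;*
   - *$CH_0(X)$ is universally trivial;*
   - *$H^3_{nr}$ of $X$ is universally trivial;*
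   - *the Fano surface of lines of $X$ has a universal 0-cycle;*
   - *the class $\theta^2/2$ is algebraic on $J$.*
3. *The very general cubic threefold has none of these properties. The very general quartic threefold and the very general sextic double solid have no universal codimension 2 cycle.*

Lines universally generate the 1-cycles of a cubic threefold [Sh]. So the very general cubic has a universally generating family but no universal codimension 2 cycle. The existence of such a threefold was asked in [V22a, §3.1].

For an abelian variety $A$, let $\delta_k$ be the Künneth projector onto $H_k(A,\mathbb Z)$. Let $P\in H^2(A\times\hat A,\mathbb Z)$ be the class of the Poincaré bundle $\mathcal P$.

**Theorem C.** *For a complex abelian variety $A$, the following are equivalent:*

- *$A$ is a direct factor of a product of Jacobians;*
- *$\delta_1$ is algebraic;*
- *all the $\delta_k$ are algebraic;*
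- *$P^p/p!$ is algebraic for every prime $p$.*

*In particular, $\delta_1$ is not algebraic on a very general principally polarized abelian variety of dimension at least 4.*

This answers Voisin's question on split abelian varieties. By contrast, integral projectors always exist in étale Chow groups [Ka].

**Theorem D.** *Let $A$ be a very general principally polarized abelian variety of dimension at least 4. Let $Y\to A$ be the Albanese morphism of a variety $Y$. If the kernel of $\mathrm{Br}(A)\to\mathrm{Br}(Y)$ contains an element of even order, then $Y$ has no universal 0-cycle. This applies to every Brauer–Severi variety over $A$ whose Brauer class has even order.*

This answers both parts of [V22b, Question 1.5] negatively. The first part of that question is due to Colliot-Thélène.

Theorem A is sharp in several respects.

- The Artin–Mumford threefold [AM] has $J=0$, so (ii) does not imply (i).
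- By [V15], (i) and (iii) do not imply (ii).
- By Ottem's example [Ot], the decomposition in (c) cannot always be lifted to the Chow group.

We do not settle whether every rationally connected threefold has a universally generating family.

### Method

We lift a universal cycle to $K_0(J\times X)$ and pair it with itself along $X$. This gives a class in $K_0(J\times J)$, whose Chern character we arrange to have only odd Künneth degrees. Adams operations and the Fourier–Mukai transform then isolate, modulo $p$, a nondegenerate class $\ell\in H^1(J)\otimes H^1(J)$. A K-theory class with Chern character $\ell$ has Chern classes $\ell^k/k!$. For $k=2g-1$ this is the 1-cycle we need.

Two classical ideas lie behind this. One is Mattuck's computation of the Chern classes of Picard bundles [Mat]. The other is the use of Chern classes of the self-pairing of a universal sheaf, due to Ellingsrud–Strømme, Beauville and Markman (see [Mar]). The results of [EGFS] are used only for statements about very general varieties.

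## 2. Conventions and standard facts

We write $H^k(Y)=H^k(Y,\mathbb Z)/\text{torsion}$, so that $H^*(Y\times Y')=H^*(Y)\otimes H^*(Y')$. Classes in $H^a(Y)\otimes H^b(Y')$ have *bidegree* $(a,b)$. Bidegree always refers to the Künneth decomposition, never to Hodge type.

A class is *algebraic* if it is the class of a cycle with integer coefficients. It is *$p$-algebraic* if some multiple of it by an integer prime to $p$ is algebraic. A class that is $p$-algebraic for every prime $p$ is algebraic.

### K-theory

We use Grothendieck–Riemann–Roch and the following facts about the algebraic Grothendieck ring $K_0(Y)$; see [Fu, FL].

**(K1)** The Chern classes of $y\in K_0(Y)$ are algebraic, and
$$c(y)=\exp\Big(\sum_{j\ge1}(-1)^{j-1}(j-1)!\,\mathrm{ch}_j(y)\Big).$$

**(K2)** A cycle $Z=\sum n_iZ_i$ of codimension $k$ has a *lift* $\sum n_i[\mathcal O_{Z_i}]\in K_0(Y)$. Its Chern character is $[Z]$ plus terms of degree $>2k$.

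**(K3)** The Adams operations satisfy $\mathrm{ch}_j(\psi^ry)=r^j\mathrm{ch}_j(y)$. For $p$ prime, $\psi^py-y^p\in pK_0(Y)$.

### Abelian varieties

Let $A$ and $B$ be abelian varieties of dimension $g\geq 1$. A class of bidegree $(k,k)$ on $A\times B$ is given by a square integer matrix. We call it *nondegenerate mod $p$* if its determinant is prime to $p$.

**(A1)** For $y\in K_0(A)$, the class $\mathrm{ch}(y)$ is integral. This follows from Bott's integrality theorem, since a torus is stably a wedge of spheres.

**(A2)** If $x\in\bigoplus_{j>0}H^{2j}(A)$, then $x^{[k]}:=x^k/k!$ is integral. Indeed, $x$ is a sum of commuting integral classes of square zero. We have
$$(x+x')^{[k]}=\sum_i x^{[i]}x'^{[k-i]},\qquad (px)^{[k]}=p^kx^{[k]}.$$
So $x^{[k]}$ and $e^x$ modulo $p$ depend only on $x$ modulo $p$.

**(A3)** If $\ell$ has bidegree $(1,1)$ on $A\times B$, the matrix of $\ell^{[k]}$ is, up to sign, the $k$-th exterior power of the matrix of $\ell$. So if $\ell$ is nondegenerate mod $p$, then so is $\ell^{[k]}$ for $k\le 2g$.

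**(A4)** The class $P$ has bidegree $(1,1)$ and is unimodular. The Fourier transform, with kernel $e^P=\mathrm{ch}(\mathcal P)$, gives isomorphisms $H^k(A)\to H^{2g-k}(\hat A)$ compatible with the Hodge structures. The inverse is, up to a sign in each degree, the Fourier transform of $\hat A$ [Be].

We compose correspondences, in K-theory and in cohomology, by
$$v\circ u=\mathrm{pr}_{13*}(\mathrm{pr}_{12}^*u\cdot \mathrm{pr}_{23}^*v).$$
Abelian varieties have trivial Todd class, so $\mathrm{ch}$ commutes with composition of correspondences between them.

### The Jacobian index

Consider the integers $n$ such that multiplication by $n$ factors into homomorphisms $A\to J(C)\to A$ for some curve $C$. They form an ideal of $\mathbb Z$, as one sees by taking disjoint unions of curves. This ideal is nonzero by Poincaré reducibility. Let $j(A)$ be its positive generator.

Thus $j(A)=1$ if and only if $A$ is a direct factor of a product of Jacobians. Since Jacobians are self-dual,
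$$j(\hat A)=j(A)=j(A\times\hat A).$$

## 3. K-theoretic criteria

In this section $p$ is a prime, and $A$ and $B$ are abelian varieties of dimension $g\ge1$.

**Lemma 3.1.** *Suppose that $A\times B$ carries a 1-cycle $z$ whose component of bidegree $(2g-1,2g-1)$ is nondegenerate mod $p$. Then $p\nmid j(A)$.*

*Proof.* Write $z=\sum n_i(f_i,g_i)_*[C_i]$, with smooth curves $C_i$ and morphisms $f_i:C_i\to A$, $g_i:C_i\to B$. Consider
$$h=\sum_i n_i\,f_{i*}\circ g_i^*:\ \hat B\longrightarrow\prod_iJ(C_i)\longrightarrow A .$$
The induced map $H^1(B)=H_1(\hat B)\to H_1(A)$ corresponds, up to sign, to the bilinear form
$$(\alpha,\beta)\mapsto\sum_i n_i\int_{C_i}f_i^*\alpha\cup g_i^*\beta=\int_{A\times B}[z]\cup(\alpha\otimes\beta)$$
on $H^1(A)\times H^1(B)$. By hypothesis its determinant is prime to $p$. So $h$ is an isogeny of degree $n$ prime to $p$.

There is an isogeny $h':A\to\hat B$ with $hh'=n$. Hence multiplication by $n$ factors through $\prod J(C_i)$. ∎

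Put
$$R_+=\bigoplus_{a>b}H^a(A)\otimes H^b(B).$$

**Proposition 3.2.** *Let $y\in K_0(A\times B)$. Suppose that*
$$\mathrm{ch}_1(y)+\dots+\mathrm{ch}_p(y)\equiv\ell+v\pmod p,$$
*where $v\in R_+$, and $\ell$ has bidegree $(1,1)$ and is nondegenerate mod $p$. Then $p\nmid j(A)$.*

*Proof.* By (A1), the class $(j-1)!\,\mathrm{ch}_j(y)$ is divisible by $p$ for $j>p$. So the exponent in (K1) is congruent mod $p$ to $\ell+v'$, for some $v'\in R_+$ with components of even degree. By (A2),
$$c(y)\equiv e^{\ell}e^{v'}\pmod p.$$
Now $e^{v'}\in1+R_+$ and $e^\ell R_+\subset R_+$. Therefore the component of bidegree $(2g-1,2g-1)$ of $c_{2g-1}(y)$ is congruent to $\ell^{[2g-1]}$. By (A3) it is nondegenerate mod $p$. Since $c_{2g-1}(y)$ is the class of a 1-cycle on $A\times B$, Lemma 3.1 applies. ∎

The classes that come from universal cycles have components with $a<b$ as well as $a>b$. The next result removes both kinds at once.

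**Proposition 3.3.** *Let $A$ be principally polarized, and let $y\in K_0(A\times A)$ have rank zero. Assume that:*

1. *the component of $\mathrm{ch}(y)$ of bidegree $(a,b)$ is divisible by $p$ unless $a\equiv b\equiv1\pmod{2p-2}$;*
2. *its component $\ell$ of bidegree $(1,1)$ is nondegenerate mod $p$.*

*Then $p\nmid j(A)$.*

*Proof.* Identify $\hat A$ with $A$. Define associative products on $K_0(A\times A)$ and on $H^{\mathrm{even}}(A\times A)$ by
$$y_1\star y_2=y_2\circ\mathcal P\circ y_1,\qquad u\star v=v\circ e^P\circ u .$$
Then $\mathrm{ch}(y_1\star y_2)=\mathrm{ch}(y_1)\star\mathrm{ch}(y_2)$.

If $u$ has bidegree $(a,b)$, then $e^P\circ u$ has bidegree $(a,2g-b)$. This gives the following rule.

> (∗) If $u$ and $v$ have bidegrees $(a,b)$ and $(c,d)$, then $u\star v=0$ unless $b=c$. When $b=c$, it has bidegree $(a,d)$.

If $u$ and $v$ have bidegree $(1,1)$ and matrices $U$ and $V$, then $u\star v$ has matrix $UMV$ for a fixed $M\in GL_{2g}(\mathbb Z)$. This follows from (A4) and Poincaré duality.

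Let $Y$ be the sum of the components of $\mathrm{ch}(y)$ with $a\equiv b\equiv 1\pmod{2p-2}$. By assumption 1,
$$\mathrm{ch}(y)\equiv Y,\qquad \mathrm{ch}_1(y)\equiv\ell\pmod p.$$
By (K3), choose $q\in K_0(A\times A)$ with $pq=\psi^py-y^p$. Since $y$ has rank zero,
$$\mathrm{ch}(q)=\sum_{j\ge1}p^{j-1}\mathrm{ch}_j(y)-(p-1)!\,\mathrm{ch}(y)^{[p]}.$$
By (A1), (A2) and Wilson's theorem, this gives
$$\mathrm{ch}(q)\equiv\ell+Y^{[p]}\pmod p.$$

Every component of $Y^{[p]}$ has bidegree $(a,b)$ with $a\equiv b\equiv p\pmod{2p-2}$. But $p\not\equiv1\pmod{2p-2}$, including when $p=2$. So (∗) gives
$$Y^{[p]}\star Y=0=Y\star Y^{[p]}.$$
Using (∗) once more, we obtain
$$\mathrm{ch}(q\star y\star q)\equiv\ell\star Y\star\ell=\ell\star\ell\star\ell\pmod p .$$
The right side has bidegree $(1,1)$ and is nondegenerate mod $p$. Apply Proposition 3.2 to $q\star y\star q$. ∎

## 4. Universal cycles

Let $X$ be a connected variety of dimension $2m-1$ with the following properties.

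- **(H1)** $H^k(X)=0$ for odd $k\ne2m-1$.
- **(H2)** $H^{2m-1}(X,\mathbb C)=H^{m,m-1}\oplus H^{m-1,m}$.
- **(H3)** Every class in $H^{\mathrm{even}}(X)$ is algebraic.

Then the intermediate Jacobian $J=J^{2m-1}(X)$ is principally polarized by the intersection form, up to sign. For $Z\in CH^m(T\times X)$, the homomorphism $\Phi_Z:\mathrm{Alb}(T)\to J$ acts on first homology as $[Z]_*:H_1(T)\to H^{2m-1}(X)$.

Rationally connected threefolds satisfy these hypotheses. They have no nonzero holomorphic forms of positive degree, which gives (H1) and (H2). Condition (H3) follows from the Lefschetz theorem on $(1,1)$-classes and the integral Hodge conjecture for uniruled threefolds [V06].

**Theorem 4.1.** *Let $X$ satisfy (H1)–(H3). Suppose that $Z\in CH^m(J\times X)$ satisfies $\Phi_Z=n\cdot\mathrm{id}_J$. Then every prime dividing $j(J)$ divides $n$. In particular, if $n=1$, then $J$ is a direct factor of a product of Jacobians.*

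*Proof.* We may assume $J\neq0$. Let $p$ be a prime not dividing $n$. We construct a class satisfying the hypotheses of Proposition 3.3.

*Step 1: removing the even cohomology of $X$.* By (H3), choose cycles whose classes form a basis of $H^{2i}(X)$ for each $i$. Let $f_1,\dots,f_N\in K_0(X)$ be their lifts.

Consider the integer matrix with entries
$$\chi(f_if_k)=\int_X\mathrm{ch}(f_i)\,\mathrm{ch}(f_k)\,\mathrm{td}(X).$$
An entry is zero when the two codimensions add up to more than $\dim X$. It is the intersection number when they add up to $\dim X$. The matrix is thus block anti-triangular, and its antidiagonal blocks are unimodular by Poincaré duality. So there are $f_k'\in K_0(X)$ such that $\chi(f_if_k')$ is $1$ for $i=k$ and $0$ otherwise.

Let $E_0\in K_0(J\times X)$ be a lift of $Z$, and put
$$E=E_0-\sum_i \mathrm{pr}_{J*}(E_0\cdot \mathrm{pr}_X^*f_i')\boxtimes f_i .$$
The $\mathrm{ch}(f_i)$ form a basis of $H^{\mathrm{even}}(X,\mathbb Q)$. So the part of $\mathrm{ch}(E_0)$ in $H^{\mathrm{even}}(J,\mathbb Q)\otimes H^{\mathrm{even}}(X,\mathbb Q)$ can be written $\sum e_i\otimes\mathrm{ch}(f_i)$. By Grothendieck–Riemann–Roch,
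$$\mathrm{ch}\big(\mathrm{pr}_{J*}(E_0\cdot \mathrm{pr}_X^*f_i')\big)=e_i.$$
Passing from $E_0$ to $E$ therefore removes exactly this part. By (H1),
$$\mathrm{ch}(E)=\sum_{k\ge0}w_k,\qquad w_k=\mathrm{ch}_{m+k}(E)\in H^{2k+1}(J,\mathbb Q)\otimes H^{2m-1}(X,\mathbb Q).$$
By (K2), $w_0$ is the component of $[Z]$ of bidegree $(1,2m-1)$.

*Step 2: pairing along $X$.* For $F\in K_0(J\times X)$, use the projections of $J\times J\times X$ to define
$$y(F)=\mathrm{pr}_{12*}(\mathrm{pr}_{13}^*F\cdot \mathrm{pr}_{23}^*F)\in K_0(J\times J).$$
Each product $\mathrm{pr}_{13}^*w_k\cdot \mathrm{pr}_{23}^*w_l$ has top degree along $X$. So only the constant term of $\mathrm{td}(X)$ contributes to Grothendieck–Riemann–Roch, and
$$\mathrm{ch}(y(E))=\sum_{k,l\ge0}Y_{kl},\qquad Y_{kl}=\mathrm{pr}_{12*}(\mathrm{pr}_{13}^*w_k\cdot \mathrm{pr}_{23}^*w_l).$$
The class $Y_{kl}$ has bidegree $(2k+1,2l+1)$. These bidegrees are distinct, so each $Y_{kl}$ is integral by (A1).

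As a bilinear form on $H_1(J)$, the class $Y_{00}$ is, up to sign,
$$(\alpha,\beta)\mapsto\int_X[Z]_*\alpha\cup[Z]_*\beta .$$
This is $n^2$ times a unimodular form. Hence $Y_{00}$ is nondegenerate mod $p$.

*Step 3: selecting degrees.* For $1\le r\le p-1$, choose integers $a_r$ with $a_rr^m\equiv-1\pmod p$. Put $F=\sum_r a_r\psi^rE$. Then $\mathrm{ch}(F)=\sum_k\lambda_kw_k$, where
$$\lambda_k=\sum_{r=1}^{p-1}a_rr^{m+k}\equiv-\sum_{r=1}^{p-1}r^k\equiv\begin{cases}1&\text{if }(p-1)\mid k,\\0&\text{otherwise}\end{cases}\pmod p.$$
As in Step 2,
$$\mathrm{ch}(y(F))=\sum_{k,l}\lambda_k\lambda_lY_{kl}.$$
Thus $y(F)$ has rank zero. Modulo $p$, its Chern character is concentrated in the bidegrees $(2k+1,2l+1)$ with $k$ and $l$ divisible by $p-1$. Its component of bidegree $(1,1)$ is congruent to $Y_{00}$. Proposition 3.3 gives $p\nmid j(J)$. ∎

Now let $X$ be a rationally connected threefold. Define three ideals of $\mathbb Z$.

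- $I_a$ consists of the $n$ such that $\Phi_Z=n\cdot\mathrm{id}_J$ for some $Z\in CH^2(J\times X)$.
- $I_b$ consists of the $n$ such that $\Phi_Z\circ s=n\cdot\mathrm{id}_J$ for some curve $C$, cycle $Z\in CH^2(C\times X)$ and homomorphism $s:J\to J(C)$.
- $I_c$ consists of the $n$ such that $n[\Delta_X]=n[X\times x]+[\Gamma]$ in $H^6(X\times X)$, with $\Gamma$ as in (1).

**Theorem 4.2.** *The ideals $I_a$, $I_b$ and $I_c$ are contained in the same ideals $p\mathbb Z$, for $p$ prime.*

*Proof.* We show cyclically that if one of the ideals contains an integer $n$ prime to $p$, then so does the next. The last two steps follow arguments of Voisin [V13].

*From $I_a$ to $I_b$.* Suppose $\Phi_Z=n$. By Theorem 4.1, there are homomorphisms $s:J\to J(C)$ and $\pi:J(C)\to J$ with $\pi s=n'$ prime to $p$. The homomorphism $\pi$ is induced by a morphism $f:C\to J$. The cycle $(f\times\mathrm{id})^*Z$ has Abel–Jacobi homomorphism $n\pi$. Hence $nn'\in I_b$.

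*From $I_b$ to $I_c$.* Suppose $\Phi_Z\circ s=n$. Then $s$ gives a morphism of Hodge structures $s_*:H^3(X)\to H^1(C)$, of type $(-1,-1)$, with $[Z]_*s_*=n$.

Let $\delta\in H^3(X)\otimes H^3(X)$ be the middle Künneth component of the diagonal. The class $(s_*\otimes s_*)\delta$ is an integral Hodge class of degree 2 on $C\times C$. So it is the class of a divisor $W$.

The cycle $(Z\times Z)_*W$ has class $n^2\delta$. It is supported on $\Sigma\times\Sigma$, where $\Sigma\subset X$ is the image of the support of $Z$, and $\dim\Sigma\le2$.

By (H1) and (H3), the class $[\Delta_X]-[X\times x]-\delta$ is an integral combination of classes $[V\times V']$ with $V\neq X$. Hence $n^2\in I_c$.

*From $I_c$ to $I_a$.* Let the decomposition act on $H^3(X)=H_3(X)$, from the second factor to the first. The term $X\times x$ acts as zero.

Let $\Gamma_i$ be a component of $\Gamma$, and let $S_i$ be a resolution of $\mathrm{pr}_1(\Gamma_i)$. Choose a resolution of $\Gamma_i$ that maps to $S_i$. We see that the action of $\Gamma_i$ factors through $H_3(S_i)\to H_3(X)$. The group $H_3(S_i)$ is zero if $\dim S_i\le1$, and equals $H^1(S_i)$ if $\dim S_i=2$.

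So there is a possibly disconnected surface $f:S\to X$ and a morphism of Hodge structures $\sigma:H^3(X)\to H^1(S)$, of type $(-1,-1)$, with $f_*\sigma=n$. The map $\sigma$ comes from a homomorphism $J\to\mathrm{Pic}^0(S)$. Pull the Poincaré divisor back to $J\times S$ and push it forward to $J\times X$. The resulting cycle shows that $n\in I_a$. ∎

**Proof of Theorem A.** Conditions (a), (b) and (c) say that $I_a$, $I_b$ and $I_c$, respectively, equal $\mathbb Z$. They are equivalent by Theorem 4.2. Condition (b) gives $j(J)=1$, so the minimal class is algebraic by Lemma 5.1 below. ∎

## 5. Künneth projectors and divided powers

We use the theorem of Beckmann and de Gaay Fortman [BdGF]: on a product of Jacobians, every integral Hodge class in $H_2$ is algebraic. The next lemma is a mild variant of its known consequences; compare [BdGF, V22b].

**Lemma 5.1.** *Let $n=j(A)$. For every Hodge class $\beta\in H_2(A)$, the class $n^2\beta$ is algebraic. For every divisor class $D$ on $A$ and every $k$, the class $n^{2k}D^{[k]}$ is algebraic.*

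*Proof.* Factor multiplication by $n$ as $\pi s$, through some $J(C)$. The class $s_*\beta$ is algebraic, hence so is $\pi_*s_*\beta=n^2\beta$.

By (A4), $D$ is the Fourier transform of a Hodge class $\beta\in H_2(\hat A)$. Since $j(\hat A)=n$, there is a 1-cycle of class $n^2\beta$. By (A1), its lift has Chern character $n^2\beta+r[\mathrm{pt}]$ with $r\in\mathbb Z$. Subtract $r[\mathcal O_{\mathrm{pt}}]$ and apply the Fourier–Mukai transform. This gives $y\in K_0(A)$ with $\mathrm{ch}(y)=n^2D$. By (K1), $c_k(y)=n^{2k}D^{[k]}$. ∎

**Lemma 5.2.** *Let $g=\dim A$. For $\Gamma\in CH^g(A\times A)$, put $\Gamma^*\alpha=\mathrm{pr}_{1*}([\Gamma]\cdot \mathrm{pr}_2^*\alpha)$. There is $y\in K_0(A\times\hat A)$ with*
$$\mathrm{ch}(y)\in\sum_k(\Gamma^*\otimes\mathrm{id})P^{[k]}+R_+ .$$

*Proof.* Let $\xi$ be a lift of $\Gamma$, and put $y=\mathcal P\circ\xi$. Then $\mathrm{ch}(y)$ is obtained by letting $\mathrm{ch}(\xi)$ act on the first factor of $e^P=\sum P^{[k]}$. The leading term $[\Gamma]$ gives the displayed sum. For $i>0$, the term $\mathrm{ch}_{g+i}(\xi)$ maps $H^k(A)$ to $H^{k+2i}(A)$. It therefore contributes in bidegrees $(k+2i,k)$, which belong to $R_+$. ∎

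**Lemma 5.3.** *Let $D=c_1(L)$ be a divisor class on an abelian variety, with $D^{[p]}$ $p$-algebraic. Then some $y\in K_0$ has Chern character $nD$ plus terms of degree $>2p$, with $n$ prime to $p$.*

*Proof.* Work in $K_0\otimes\mathbb Z_{(p)}$. The truncated logarithm
$$\sum_{i=1}^{p-1}\frac{(-1)^{i-1}}{i}([L]-1)^i$$
has Chern character $D+(-1)^p(p-1)!\,D^{[p]}$ plus terms of degree $>2p$. Cancel the second term using (K2), and clear denominators. ∎

**Theorem 5.4.** *Let $A$ be an abelian variety of dimension $g\geq 1$, and let $p$ be a prime. The following are equivalent:*

1. *$p\nmid j(A)$;*
2. *$\delta_1$ is $p$-algebraic;*
3. *all the $\delta_k$ are $p$-algebraic;*
4. *$P^{[p]}$ is $p$-algebraic.*

*If $\theta$ is a principal polarization on $A$, they are also equivalent to each of:*

5. *$\theta^{[p]}$ is $p$-algebraic;*
6. *$\theta^{[g-1]}$ is $p$-algebraic.*

*Proof.* Assume (1). Lemma 5.1, applied to $A$ and to $A\times\hat A$, shows that all $\theta^{[k]}$ and all $P^{[k]}$ are $p$-algebraic. This gives (4), (5) and (6). By Fourier inversion, $\delta_k=\pm\,{}^tP^{[2g-k]}\circ P^{[k]}$. This gives (3), and hence (2).

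(2)⇒(1). Let $[\Gamma]=n\delta_1$ with $p\nmid n$. Then $\Gamma^*$ is multiplication by $n$ on $H^1(A)$ and zero in the other degrees. Lemma 5.2 gives $y$ with $\mathrm{ch}(y)\in nP+R_+$. Apply Proposition 3.2.

(4)⇒(1). Apply Lemma 5.3 to $P$, and then Proposition 3.2.

(5)⇒(1). Let $y$ be given by Lemma 5.3 for $\theta$, and let $\mu:A\times A\to A$ be the addition. The class $\ell=\mu^*\theta-\mathrm{pr}_1^*\theta-\mathrm{pr}_2^*\theta$ is unimodular of bidegree $(1,1)$. The Chern character of $\mu^*y-\mathrm{pr}_1^*y-\mathrm{pr}_2^*y$ is $n\ell$ plus terms of degree $>2p$. Apply Proposition 3.2.

(6)⇒(1). The form $(\alpha,\beta)\mapsto\int_A\theta^{[g-1]}\alpha\beta$ on $H^1(A)$ is unimodular. Apply Lemma 3.1 to the diagonal image of a 1-cycle of class $n\theta^{[g-1]}$, with $p\nmid n$. ∎

We can now use the following result.

**Theorem** ([EGFS]). *Let $A$ be a very general principally polarized abelian variety of dimension at least 4, or the intermediate Jacobian of a very general cubic threefold. Then the class of every curve in $A$ is an even multiple of the minimal class.*

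By Theorem 5.4, $j(A)$ is even in both cases.

**Proof of Theorem C.** Apply Theorem 5.4 at every prime. The last assertion follows because $j(A)$ is even. ∎

Engel and Schreieder [ES] show that, on a very general principally polarized abelian $g$-fold, condition (6) fails for every prime $p\le g/2$. So if $n\delta_1$ is algebraic there, then $n$ is divisible by all these primes.

## 6. Applications

### Proof of Corollary B

A rationally connected threefold $X$ is simply connected, and $\mathrm{Br}(X)$ is the torsion subgroup of $H^3(X,\mathbb Z)$. If this group vanishes, then $H^*(X,\mathbb Z)$ is torsion-free by Poincaré duality. Condition (c) of Theorem A is then exactly (1).

For such $X$, Voisin [V15] proved that $H^3_{nr}$ is universally trivial if and only if there is a universal codimension 2 cycle.

*Part 1.* A decomposition (1) forces $\mathrm{Br}(X)=0$ [V13]. The assertion now follows from Theorem A and the result just quoted.

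*Part 2.* For a smooth cubic threefold, $CH_0$ is universally trivial if and only if the minimal class $\theta^{[4]}$ is algebraic [V17]. By Theorem A, a universal codimension 2 cycle therefore implies universal triviality of $CH_0$. Conversely, universal triviality of $CH_0$ gives (1), and hence a universal codimension 2 cycle. The equivalence with the condition on $H^3_{nr}$ was recalled above.

Let $S$ be the Fano surface. The universal line induces $\mathrm{Alb}(S)\cong J$ [CG]. Composing with it turns a universal 0-cycle on $S$ into a universal codimension 2 cycle on $X$. Conversely, by Shen's theorem [Sh], the Abel–Jacobi map of any family of 1-cycles on $X$ is induced by a family of 0-cycles on $S$ with the same base. Applied to a universal codimension 2 cycle, this gives a universal 0-cycle on $S$.

Finally, $2\theta^{[4]}$ is algebraic, being the class of the curve of lines meeting a given line [CG]. The class $2\theta^{[2]}=\theta^2$ is algebraic too. So each of $\theta^{[4]}$ and $\theta^{[2]}$ is algebraic exactly when it is 2-algebraic. These two conditions are equivalent by Theorem 5.4.

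*Part 3.* For the cubic, combine Part 2 with [EGFS]. The very general quartic threefold and sextic double solid have torsion-free cohomology, and they have no cohomological decomposition of the diagonal [V26, §2]. Apply Theorem A. ∎

**Remark.** Let $X$ be a very general cubic threefold. Consider any family of 1-cycles on $X$ whose Abel–Jacobi morphism $T\to J$ is surjective. Then every multisection of $T\to J$ has even degree. Indeed, pushing the family forward from a resolved multisection of degree $n$ gives $n\in I_a$. Since $j(J)$ is even, $n$ is even by Theorem 4.1.

### Proof of Theorem D

Let $a:Y\to A$ be the Albanese morphism, and suppose that $\Gamma'$ is a universal 0-cycle on $Y$. Put
$$\Gamma=(\mathrm{id}\times a)_*\Gamma'\in CH^g(A\times A).$$
Then $\Gamma^*=\Gamma'^*\circ a^*$, and $\Gamma^*$ is the identity on $H^1(A)$.

Since $A$ is very general, its Hodge group is $\mathrm{Sp}_{2g}$. So $\mathrm{NS}(A)=\mathbb Z\theta$, and the only endomorphisms of the Hodge structure $\Lambda=H^2(A)/\mathbb Z\theta$ are the integers. Let $e$ be the integer by which $\Gamma^*$ acts on $\Lambda$.

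For every variety $V$, the group $\mathrm{Br}(V)$ is the cokernel of $\mathrm{Pic}(V)\otimes\mathbb Q/\mathbb Z\to H^2(V,\mathbb Q/\mathbb Z)$. So $\Gamma'^*$ and $\Gamma^*$ act on Brauer groups, and $\Gamma^*$ acts on $\mathrm{Br}(A)=\Lambda\otimes\mathbb Q/\mathbb Z$ as multiplication by $e$. By hypothesis $a^*$ kills an element of order 2, and hence so does $\Gamma^*$. Therefore $e$ is even.

On $H^2(A)$, the map $\Gamma^*-e$ has image in $\mathbb Z\theta$. Thus
$$(\Gamma^*\otimes\mathrm{id})P^{[2]}=eP^{[2]}+\theta\otimes\theta'$$
for an integral Hodge class $\theta'\in H^2(\hat A)$. Choose line bundles $L$ and $L'$ with classes $\theta$ and $\theta'$. Let $y$ be given by Lemma 5.2, and put
$$y'=y-([L]-1)\boxtimes([L']-1).$$
Then
$$\mathrm{ch}_1(y')+\mathrm{ch}_2(y')\in P+eP^{[2]}+R_+ .$$
As $e$ is even, Proposition 3.2 with $p=2$ shows that $j(A)$ is odd. This contradicts [EGFS].

Finally, if $Y\to A$ is a Brauer–Severi variety, then this map is the Albanese morphism of $Y$, and the Brauer class vanishes on $Y$. ∎

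For example, take $g=4$ and linearly independent classes $\alpha,\beta\in H^1(A,\mathbb Z/2)$. The product $\alpha\cup\beta$ is neither $0$ nor $\theta$ mod 2, so the quaternion algebra $(\alpha,\beta)$ is nonzero in $\mathrm{Br}(A)$. The associated smooth conic bundle over $A$ is a fivefold with no universal 0-cycle.
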